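\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}

\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\mathsf a}
\newcommand{\lb}{\mathsf b}
\newcommand{\lv}{\mathsf v}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{#1}\ }

\title{\bf Volume growth of random triangulations\\ coupled with a critical Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the ball of radius $\rho$ in the critical Infinite Ising Planar Triangulation has $\rho^{d+o(1)}$ vertices, where $d>4$ is the dimension of $\sqrt3$-Liouville quantum gravity, and that a critical Ising triangulation of size $n$ has diameter $n^{1/d+o(1)}$. The proof builds these triangulations from independent letters and shows that they are matings of two asymptotically Brownian trees with correlation $1/\sqrt2$. It then identifies the growth exponent of any stationary mating of trees that is Brownian up to polynomially small errors.
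\end{abstract}

\section{Introduction}

The volume of balls was one of the first quantities to be computed in the Uniform Infinite Planar Triangulation of Angel and Schramm \cite{AS}: Angel \cite{An} showed that it grows like the fourth power of the radius. The exponent $4$ is the metric signature of pure gravity. A critical Ising model has long been expected to change this geometry, since it changes the enumeration exponent, as was found by Boulatov and Kazakov \cite{BK}.

Albenque, M\'enard and Schaeffer \cite{AMS} made the question precise by constructing the local limit of Ising-weighted triangulations, the Infinite Ising Planar Triangulation (IIPT). At the critical temperature, its growth exponent should be the dimension $d_\gamma$ of $\gamma$-Liouville quantum gravity (LQG) for $\gamma=\sqrt3$. They left this problem open, observing that the mating-of-trees method, which gives such exponents for other decorated maps, did not seem to cover the Ising model. We show that it does, and we prove the predicted exponent.

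\subsubsection*{Main results}

Triangulations are rooted, and may have loops and multiple edges. Let $\nu=1+1/\sqrt7$ be the critical parameter. We write $\P_n$ for the law on triangulations of the sphere with $3n$ edges and with spins in $\{\oplus,\ominus\}$ on the vertices, in which a configuration $T$ with $m(T)$ monochromatic edges has probability proportional to $\nu^{m(T)}$. By \cite[Theorem 1]{AMS}, the laws $\P_n$ converge locally to the law $\P_\infty$ of the critical IIPT. Let $|B_\rho(x)|$ be the number of vertices within graph distance $\rho$ of a vertex $x$, which is the root if omitted.

The exponent $d_\gamma>2$ of Ding and Gwynne \cite{DG} is the Hausdorff dimension of the $\gamma$-LQG metric \cite{DDDF,GM,GP}. The value of $d=d_{\sqrt3}$ is unknown, but the bounds of \cite{DG} give
\[
4.18<\frac{7+\sqrt{31}}3\le d\le 3\sqrt2<4.25.
\]
We say that an event depending on a parameter $n\to\infty$ holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $O(n^{-A})$ for every $A$.

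\begin{theo}\label{th:IIPT}
For every $\eps>0$, the critical IIPT satisfies $\rho^{d-\eps}\le|B_\rho|\le\rho^{d+\eps}$ w.o.p.\ as $\rho\to\infty$. In particular, almost surely,
\[
\lim_{\rho\to\infty}\frac{\log|B_\rho|}{\log\rho}=d_{\sqrt3}>4 .
\]
\end{theo}

For finite triangulations, the estimate holds around all vertices at once.

\begin{theo}\label{th:finite}
For every $\eps>0$, the following holds w.o.p.\ under $\P_n$. The diameter lies between $n^{1/d-\eps}$ and $n^{1/d+\eps}$, and
\[
n^{-\eps}\rho^d\le|B_\rho(x)|\le n^\eps\rho^d\qquad\text{for every vertex $x$ and every }1\le\rho\le n^{1/d}.
\]
\end{theo}

The proof has two independent halves, which meet in the following property.

\begin{defi}\label{def:NB}
Let $Z=(L_i,R_i)_{i\in\Z}$ be a walk with $Z_0=0$ and stationary increments in $\{-1,0,1\}^2$, extended to $\R$ by linear interpolation. It is \emph{nearly Brownian} with covariance $\Sigma$ if there is $\kappa\in(0,1/2)$ such that, for every $A$ and all large integers $m$, it can be coupled with a two-sided Brownian motion $W$ of covariance $\Sigma$ so that, for every $j\in\Z$,
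\[
\P\Big(\sup_{0\le t\le m}\big|(Z_{jm+t}-Z_{jm})-(W_{jm+t}-W_{jm})\big|>m^{1/2-\kappa}\Big)\le m^{-A}.
\]
\end{defi}

In Sections \ref{sec:enum} and \ref{sec:walk}, we generate critical Ising triangulations from an i.i.d.\ word on four letters. The two boundary lengths of the growing map form a walk, whose increments are not independent.

\begin{theo}\label{th:walk}
The encoding walk of critical Ising triangulations is nearly Brownian with covariance
\[
\Sigma=\begin{pmatrix}1/\alpha&1\\1&2\alpha\end{pmatrix},\qquad\alpha=\frac{5+\sqrt7}{12}.
\]
The correlation is $1/\sqrt2$, which is $-\cos(\pi\gamma^2/4)$ for $\gamma=\sqrt3$.
\end{theo}

For a continuous path $(L,R)$, let $d_L(s,t)=L_s+L_t-2\min_{[s,t]}L$ be the distance in the tree coded by $L$, define $d_R$ likewise, and set $\delta=d_L\wedge d_R$. An \emph{$h$-chain} of length $k$ is a sequence of times $t_0,\dots,t_k$ with $\delta(t_{i-1},t_i)\le h$ for all $i$. For a walk, these times are required to be integers. Let $\Delta_h(s,t)$ be the least length of an $h$-chain from $s$ to $t$, and
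\[
\cB_h(\rho)=\{t:\Delta_h(0,t)\le\rho\}.
\]
We will see that the graph distance is comparable to $\Delta_1$. The second half of the proof, in Sections \ref{sec:BM} and \ref{sec:transfer}, does not involve the Ising model.

\begin{theo}\label{th:univ}
Let $\gamma\in(0,2)$, and let $Z$ be nearly Brownian with correlation $-\cos(\pi\gamma^2/4)$. For every $\eps>0$, w.o.p.\ as $\rho\to\infty$, the set $\cB_1(\rho)$ contains all integers $|i|\le\rho^{d_\gamma-\eps}$ and has at most $\rho^{d_\gamma+\eps}$ elements.
\end{theo}

Theorems \ref{th:IIPT} and \ref{th:finite} are deduced in Section \ref{sec:end}.

\subsubsection*{Connection with other works}

Previous work on Ising triangulations concerns enumeration, local limits, recurrence, interfaces and spin clusters \cite{BBM,AMS,CT,AM}. To our knowledge, the existence of a growth exponent was not known for this model. We use two results of \cite{AMS}: the local convergence and the asymptotics of the partition function.

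Our encoding is inspired by Sheffield's inventory model \cite{Sh}, which rests on a bijection of Bernardi \cite{Be} and describes self-dual Fortuin--Kasteleyn (FK) maps with unrestricted face degrees. Triangulations are not self-dual, and they require different rules. Our variance computation adapts an idea of \cite{Sh}, and our count of living pieces plays the role of the count of unmatched flexible orders in \cite{GMS}. The underlying functional equation is of the kind used for the Potts model by Eynard and Bonnet \cite{EB}. We solve it with Tutte's invariants, as in \cite{BBM,AMS}.

Gwynne, Holden and Sun \cite{GHS} introduced the idea of estimating distances by coupling an encoding walk with Brownian motion. Together with \cite{DG}, it gives the exponent $d_\gamma$ for several maps encoded by walks with independent steps. That argument needs a coupling with polylogarithmic error. Ours has a polynomial error, so we compare the two geometries one scale at a time. The continuum inputs come from \cite{DMS,AFS,GS}.

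Finally, a recent preprint \cite{OAI} establishes Gromov--Hausdorff--Prokhorov convergence to LQG for the self-dual FK maps. This is a stronger type of statement for a different model, and we do not use it. We do not prove a metric scaling limit for Ising triangulations.

\section{Enumerative results}\label{sec:enum}

\subsection{Building triangulations with spins from a random word}

Set
\[
u=1-\frac1\nu=\frac{\sqrt7-1}6,\quad\alpha=\frac{1+u}2,\quad\beta=\frac u{1+u},\quad p=1-\alpha-\beta,\quad z_c=\frac{5u^3}8=\frac{25\sqrt7-55}{864}.
\]
These constants satisfy
\begin{equation}\label{eq:const}
6u^2+2u=1,\qquad2\alpha\beta=u,\qquad u\alpha p=2z_c .
\end{equation}

A \emph{piece of type $(\ell,r)$} is a planar map with spins, whose outer face has degree $\ell+r$ and whose other faces are triangles. The boundary need not be simple. Its successive corners are $c_0,c_1,\dots,c_{\ell+r}=c_0$, where $c_0$ is a distinguished corner called the \emph{base}, and we require spin $\oplus$ at $c_0,\dots,c_\ell$. The corner $c_\ell$ is the \emph{tip}. The type is part of the data. The only piece of type $(0,0)$ is a single $\oplus$ vertex. We write $v(M)$ for the number of vertices of $M$.

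We read independent letters $\la,\la',\lb,\lv$, with respective probabilities $1/2,\,u/2,\,\beta,\,p$. Thus $\la$ and $\la'$ together have probability $\alpha$. The letters act on a stack of pieces as follows, where $(\ell,r)$ is the type of the top piece.
\begin{itemize}
\item $\lv$: a piece of type $(0,0)$ is \emph{born} and put on top of the stack.
\item $\la$ or $\la'$, if $r\ge2$: a new edge from $c_\ell$ to $c_{\ell+2}$ encloses a triangle, and the type becomes $(\ell,r-1)$.
\item $\la$ or $\la'$, if $r=1$: the type becomes $(\ell+1,0)$.
\item $\la$, if $r=0$: nothing happens.
\item $\lb$, if $\ell\ge1$: the type becomes $(\ell-1,r+1)$.
\item $\la'$, if $r=0$: the top piece \emph{dies wired}. It is merged with the piece below by a bridge from its base to the tip of that piece, whose type increases by $(\ell+1,1)$.
\item $\lb$, if $\ell=0$: the top piece \emph{dies free}. With probability $1/2$ all its spins are flipped. It is merged in the same way, and the type of the piece below increases by $(0,r+2)$.
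\end{itemize}
Read backwards, these rules peel the map along an interface between wired and free boundary conditions, as is done for bond percolation in \cite{AC}. The number $u$ is the FK probability that a monochromatic edge is open. We will not need this interpretation.

The life of a piece depends only on the letters and coin flips that follow its birth.

\begin{lemm}\label{lem:green}
Let $M$ be a piece of type $(\ell,r)$. The expected number of times at which a newborn piece is on top of the stack and equal to $M$ is
\[
G(M)=2^{\ell+1}\alpha^{-r}z_c^{v(M)-1}\nu^{m(M)}.
\]
\end{lemm}

\begin{proof}
Decomposing according to the last letter read gives equations for these expectations. For a fixed map with spins, they are the equations for the Green function of a Markov chain on finitely many types, killed at each step with probability at least $p$. Their source terms involve only maps with fewer edges. By induction they have a unique solution, so it suffices to check that $G=G(M)$ satisfies them.

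Suppose $r=0$. Staying at $M$ with the letter $\la$ contributes $G/2$. If $\ell\ge1$, arriving from type $(\ell-1,1)$ contributes $\alpha\cdot G/(2\alpha)=G/2$. If $\ell=0$, the birth contributes $1=G/2$.

Suppose $r\ge1$. Let $e$ be the edge along the boundary side from $c_\ell$ to $c_{\ell+1}$. Put $\nu_e=\nu$ if $e$ is monochromatic and $\nu_e=1$ otherwise. If $e$ is monochromatic, arriving from type $(\ell+1,r-1)$ contributes $2\alpha\beta G=uG$. The only other possibility is that the last letter created $e$, and exactly one of the following cases occurs.
\begin{enumerate}
\item The edge $e$ is not a bridge. Then $M\setminus e$ has type $(\ell,r+1)$, and the contribution is $\alpha G(M\setminus e)$.
\item It is a bridge whose other side is among the first $\ell$ sides. Removing it leaves pieces $M_1,M_2$ of types $(\ell-1-k,r-1)$ and $(k,0)$. The contribution is $G(M_1)\,p\,G(M_2)\,u/2$.
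\item It is a bridge whose other side is among the last $r-1$ sides. Removing it leaves pieces $M_1,M_2$ of types $(\ell,r-2-k)$ and $(0,k)$, after flipping $M_2$ if its base is $\ominus$. The contribution is $G(M_1)\,p\,G(M_2)\,\beta/2$.
\end{enumerate}
By \eqref{eq:const}, the contribution equals $G/\nu_e$ in each case. Since $u+1/\nu=1$, the total is $G$.
\end{proof}

\subsection{The lifetime of a piece}

Let $\tau$ be the time between the birth and the death of a piece. Let $q_{j,\ell}$ be $p$ times the probability that, $j\ge0$ steps after its birth, the piece is on top with type $(\ell,0)$.

\begin{prop}\label{prop:life}
We have $\P(\tau>n)=O(n^{-2/3})$ and $\E\tau=\infty$. Moreover,
\begin{equation}\label{eq:q}
\sum_{j,\ell}q_{j,\ell}=2\beta,\qquad\sum_{j,\ell}(\ell+1)q_{j,\ell}=\frac{2\beta}u .
\end{equation}
\end{prop}

\begin{proof}
The proof solves the equation satisfied by the generating series of pieces.

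\step{1 - The functional equation.}
Let $Q_{\ell,r}=\sum z^{v(M)-1}\nu^{m(M)}$, summed over the pieces of type $(\ell,r)$. By Euler's formula, finitely many pieces have a given number of vertices. We have $Q_{\ell,1}=Q_{\ell+1,0}$, and the decomposition of the previous proof gives, for $r\ge1$,
\[
Q_{\ell,r}=uQ_{\ell+1,r-1}+Q_{\ell,r+1}+z\sum_{k=0}^{\ell-1}Q_{k,0}Q_{\ell-1-k,r-1}+2z\sum_{k=0}^{r-2}Q_{0,k}Q_{\ell,r-2-k}.
\]
Introduce the following series in $z$, whose coefficients are Laurent polynomials:
\begin{gather*}
Q(x,y)=z\sum_{\ell,r}\frac{Q_{\ell,r}}{x^{\ell+1}y^{r+1}},\qquad\omega(x)=\frac zu\sum_\ell\frac{Q_{\ell,0}}{x^{\ell+1}},\qquad f(y)=z\sum_r\frac{Q_{0,r}}{y^{r+1}},\\
\mu(x)=x+\omega(x)-\alpha,\qquad\tilde\mu(y)=\frac{y-y^2-2f(y)}u-\alpha .
\end{gather*}
Summing the recursion gives
\begin{equation}\label{eq:kernel}
u\big(\tilde\mu(y)-\mu(x)\big)Q(x,y)=u\,\omega(x)(1-x-y)-uf(y)+z .
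\end{equation}

\step{2 - An invariant.}
By Hensel's lemma there are unique series $x,y^*\in\R(y)[[z]]$, with constant terms $(y-y^2)/u$ and $1-y$, such that $\mu(x)=\tilde\mu(y)=\tilde\mu(y^*)$. Denote this common value by $\mu$, and put
\[
\zeta=x-\tfrac12,\qquad A(y)=y-\omega(x)-\tfrac12,\qquad\vartheta=2(z_c-z)/u .
\]
The right side of \eqref{eq:kernel} vanishes at $(x,y)$. Substitute $2f(y)=y-y^2-u(\mu+\alpha)$ and $\omega=\mu+u/2-\zeta$. Using \eqref{eq:const}, this vanishing becomes
\[
A(y)^2+\zeta^2=\mu^2+\vartheta .
\]
The same holds at $(x,y^*)$. Since $y^*\ne y$, we get $A(y^*)=-A(y)$. As $A(y)-\zeta=y-\alpha-\mu$, the series
\begin{equation}\label{eq:H}
H(y)=\tilde\mu(y)^2+\vartheta-\big(y-\alpha-\tilde\mu(y)\big)^2
\end{equation}
equals $2A(y)\zeta$. Hence $H^2$ is invariant under $y\mapsto y^*$.

Put $w=y-1/2$. Coefficientwise in $z$, as $w\to\infty$, we have $u\tilde\mu=u^2-w^2+O(1/w)$ by \eqref{eq:const}, and therefore $H=-2w^3/u+3uw+O(1)$. It follows that the invariant $H^2+4u\tilde\mu^3$ is $O(w^3)$. Its first nonzero coefficient is a Laurent polynomial in $y$ of degree at most $3$, invariant under $y\mapsto1-y$. Such a Laurent polynomial has no pole at $0$, so it is an affine function of $y-y^2$. We can subtract the corresponding affine function of $\tilde\mu$, multiplied by a power of $z$, and repeat. We obtain $c_0,c_1\in\R[[z]]$ such that, with $C(\mu)=-u\mu^3+c_1\mu+c_0$,
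\begin{equation}\label{eq:inv}
H(y)^2=4C(\tilde\mu(y)),\qquad(x-\tfrac12)^2\big(\mu(x)^2+\vartheta-(x-\tfrac12)^2\big)=C(\mu(x)).
\end{equation}
The second identity follows from $H=2A\zeta$. It also holds when $x$ is an indeterminate, since no nonzero Laurent polynomial vanishes at $(y-y^2)/u$.

\step{3 - A rational parametrization.}
Let $\mu_0=\mu(1/2)$. Since $\mu'(1/2)=1+O(z)$, the second identity shows that $\mu_0$ is a double root of $C$. Thus $C(\mu)=-u(\mu-\mu_0)^2(\mu+2\mu_0)$.

Let $y_1=1-u+O(z)$ be the series solving $y_1-\alpha=\tilde\mu(y_1)$, and let $\mu_1=y_1-\alpha$. Equivalently,
\begin{equation}\label{eq:f}
2f(y_1)=y_1(1-u-y_1).
\end{equation}
The constant term of $\tilde\mu'(y_1)$ is $(2u-1)/u\ne0$. So, by \eqref{eq:H} and \eqref{eq:inv}, $\mu_1$ is a double root of $(\mu^2+\vartheta)^2-4C(\mu)$:
\[
(\mu_1^2+\vartheta)^2=-4u(\mu_1-\mu_0)^2(\mu_1+2\mu_0),\qquad\mu_1(\mu_1^2+\vartheta)=3u(\mu_0^2-\mu_1^2).
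\]
At $z=0$ we have $\mu_0=-u/2$ and $\mu_1=(1-3u)/2$. Define the series $s$ by $\mu_0=-(1+s)\mu_1$. Its constant term $(4u-1)/(1-3u)$ is positive. The two equations give
\[
\mu_1=\frac{9us^2}{4(1+2s)},\qquad\vartheta=\frac{27u^2s^3(8+17s+8s^2)}{16(1+2s)^2}.
\]
The last expression has a positive derivative for $s>0$. Hence $s$, $\mu_0$ and $\mu_1$ extend analytically along $z\in[0,z_c)$, with $\mu_1>0$, and
\begin{equation}\label{eq:23}
-\mu_0\asymp\mu_1\asymp(z_c-z)^{2/3}\qquad\text{as }z\uparrow z_c .
\end{equation}

\step{4 - Back to the stack.}
Let $V$ be the number of vertices of a piece when it dies. By Lemma \ref{lem:green},
\[
\E\big[(z/z_c)^V;\text{ dies wired}\big]=\frac{u^2}{2z_c}\,\omega(\tfrac12),\qquad\E\big[(z/z_c)^V;\text{ dies free}\big]=\frac u{z_c}f(\alpha).
\]
In particular, $\omega(x)$ and $f(y)$ converge absolutely for $|z|\le z_c$, $|x|\ge1/2$ and $|y|\ge\alpha$. Since $y_1>\alpha$, analytic continuation shows that \eqref{eq:f} and $\omega(1/2)=u/2+\mu_0$ hold on all of $[0,z_c)$. The first expectation is thus $2/5+u^2\mu_0/(2z_c)$. The second is at least $uf(y_1)/z_c=3/5-O(\mu_1)$.

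By \eqref{eq:23}, the piece dies almost surely, and $1-\E[(z/z_c)^V]\asymp(z_c-z)^{2/3}$. Hence $\E V=\infty$ and $\P(V>n)=O(n^{-2/3})$. Now $V\le\tau$, and $V$ counts the letters $\lv$ read during the life of the piece. Hoeffding's inequality gives the claims on $\tau$.

Finally, take $z=z_c$. Then $\omega(1/2)=u/2$, and \eqref{eq:inv} becomes $\zeta^4=\mu^2(\zeta^2+u\mu)$ for $\zeta=x-1/2\ge0$. This forces $\mu=o(\zeta)$ as $\zeta\downarrow0$, so the right derivative of $\omega$ at $1/2$ is $-1$. Since $\sum_jq_{j,\ell}=p\,2^{\ell+1}Q_{\ell,0}$, this value and this derivative give the two identities \eqref{eq:q}.
\end{proof}

\section{The encoding walk}\label{sec:walk}

\subsection{Definition and comparison with the graph distance}

Let $(X_i)_{i\in\Z}$ be a two-sided sequence of independent letters. Time $i$ refers to the situation just after $X_i$ is read. Each letter $\lv$ gives birth to a piece, and any two lifetimes are nested or disjoint.

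Let $0\ge j_1>j_2>\cdots$ be the birth times of the pieces alive at time $0$. The time $j_1$ is a stopping time for the word read backwards. An older piece is alive at time $0$ if and only if it is alive at time $j_1-1$, and its type is the same at both times. Therefore the $j_k$ form a renewal sequence, marked by i.i.d.\ types. The expected number of its terms is $p\,\E\tau=\infty$, so it never terminates. In particular, there is a youngest living piece at every time, which is the top piece.

Define the \emph{encoding walk} by $Z_0=0$ and
\[
Z_i-Z_{i-1}=\begin{cases}(1,1)&\text{if }X_i=\lv,\\(-1,1)&\text{if }X_i=\lb,\\(0,-1),\ (1,-1),\ (0,0)&\text{if }X_i\in\{\la,\la'\}\text{ and }r\ge2,\ r=1,\ r=0\text{ respectively},\end{cases}
\]
where $r$ refers to the top piece at time $i-1$. The increments are stationary. A piece born at time $j$ satisfies $Z_i\ge Z_j$ coordinatewise while it lives, and its type is $Z_i-Z_j$ whenever it is on top.

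Let $\mathcal C$ be the event that a piece is born at time $0$ and has type $(0,2)$ just before its death. On $\mathcal C$, let $\tau$ be the time of this death and $T$ the piece at time $\tau-1$. For $0\le i<\tau$, let $x_i$ be the vertex of $T$ at the tip of the top piece at time $i$.

\begin{lemm}\label{lem:qi}
On $\mathcal C$, for all $0\le s,t<\tau$,
\[
\tfrac13d_T(x_s,x_t)\le\Delta_1(s,t)\le5d_T(x_s,x_t)+4 .
\]
\end{lemm}

\begin{proof}
Draw each bridge when the corresponding piece is born rather than when it dies. The stack then forms a single map. At time $i$, its boundary consists of a left path of length $L_i$ and a right path of length $R_i$, both going from $x_0$ to $x_i$. A step $(1,1)$ appends a new vertex to both paths. A step $(\mp1,\pm1)$ moves the last edge of one path to the end of the other. A step $(0,-1)$ replaces the last two edges of the right path by a new edge.

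The $k$-th vertex of the left path is unchanged while $L\ge k$, and that of the right path is unchanged while $R\ge k+1$. Hence $d_T(x_s,x_t)\le\delta(s,t)+2$. Set $x_t=x_0$ for $t\notin[0,\tau)$. If $s\in[0,\tau)$, $t\notin[0,\tau)$ and $\delta(s,t)\le1$, then $L_s\le1$ or $R_s\le3$. So each step of a $1$-chain moves by at most $3$ in $T$, which is the first inequality.

For the second, we claim that each time $i$ is within $\Delta_1$-distance $2$ of the time at which $x_i$ was created. Let $i'\ge0$ be minimal with $d_L(i',i)=0$, so that $x_{i'}=x_i$. Either $i'=0$ or $L$ increases at time $i'$. In both cases the top piece has $r=0$ at time $i'$. Thus $x_i$ is its base vertex, created at its birth time $j$, and $d_R(j,i')=0$. This proves the claim.

An edge drawn at time $i$ joins $x_i$ to some $x_s$ with $\delta(s,i)\le1$. Indeed, take $s=i-1$ for a bridge, and otherwise take the last $s<i$ with $R_s=R_i-1$. The creation times of adjacent vertices are therefore within distance $5$, and the inequality follows.
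\end{proof}

\subsection{Proof of Theorem \ref{th:walk}}

Let $\chi_i$ be the indicator that the top piece has $r=0$ at time $i$. Inspecting the rules, we see that the $i$-th increment of $\widehat Z_i=Z_i-(\chi_i,0)$ is $\phi(X_i)+\chi_{i-1}\psi(X_i)$, where
\[
\begin{array}{c|cccc}&\la&\la'&\lb&\lv\\\hline\phi&(0,-1)&(0,-1)&(-1,1)&(0,1)\\\psi&(0,1)&(1,1)&(1,0)&(1,0)\end{array}
\]
We have $\E\psi(X_0)=g:=(1/2,\alpha)$ and $\E\phi(X_0)=-2\beta g$. Let $\chi_i^a$ be the indicator that $\chi_i=1$ and that the top piece was born strictly after time $a$. Set
\[
S_{a,n}=\sum_{a<i\le n}\big(\phi(X_i)+\chi_{i-1}^a\psi(X_i)\big),\qquad S_n=S_{0,n}.
\]
The vector $S_{a,n}$ depends only on $X_{a+1},\dots,X_n$. Below, $s\ge2$ is arbitrary, and constants may depend on $s$.

\step{1 - Almost additivity.}
Let $D_a$ be the number of pieces born in $(0,a]$ and alive at time $a$. Proposition \ref{prop:life} gives $\E D_a=O(a^{1/3})$. As $D_a$ counts renewals, $\P(D_a\ge k+k')\le\P(D_a\ge k)\P(D_a\ge k')$, so $\|D_a\|_s=O(a^{1/3})$.

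Whenever a piece is on top with $r=0$, the next letter kills it with probability at least $u/2$. The number of times $i\ge a$ at which one of these $D_a$ pieces is in this situation is thus dominated by a sum of $D_a$ independent geometric variables. Therefore
\begin{equation}\label{eq:add}
\Big\|\sup_{n\ge a}|S_n-S_a-S_{a,n}|\Big\|_s=O(a^{1/3}).
\end{equation}
For the same reason, $q_j=\sum_\ell q_{j,\ell}$ satisfies $\sum_{j\ge n}q_j\le(2p/u)\P(\tau>n)=O(n^{-2/3})$. Since $\E\chi_i^0=\sum_{j<i}q_j$, the first identity of \eqref{eq:q} yields
\begin{equation}\label{eq:mean}
\E[S_{i+1}-S_i]=(\E\chi_i^0-2\beta)\,g=O\big((i+1)^{-2/3}\big),\qquad\E S_n=O(n^{1/3}).
\end{equation}
Split $(0,n]$ dyadically. By \eqref{eq:add}, $S_n$ is a sum of $n$ independent bounded terms and, for each $j$, of at most $n2^{-j}$ independent errors with $L^s$ norm $O(2^{j/3})$. The Marcinkiewicz--Zygmund inequality gives
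\[
\|S_n-\E S_n\|_s\le C\sum_{j\ge0}(n2^{-j})^{1/2}2^{j/3}=O(\sqrt n).
\]

\step{2 - The covariance.}
Write $Y_i=S_{i+1}-S_i$ and $v_i=\E[(\chi_i^0-2\beta)S_i]$, viewed as columns. Conditioning on the first $i$ letters gives
\[
\E[S_{i+1}S_{i+1}^\top-S_iS_i^\top]=\E[Y_iY_i^\top]+gv_i^\top+v_ig^\top .
\]
For $j<i$, the event that the top piece at time $i$ was born at time $i-j$ and has type $(\ell,0)$ has probability $q_{j,\ell}$. It is independent of the letters before time $i-j$. On this event, $S_i=S_{i-j-1}+(\chi_{i-j-1}^0+\ell,1)$. Hence
\[
v_i=\sum_{j<i}\sum_\ell q_{j,\ell}\,(\E\chi_{i-j-1}^0+\ell,\,1)+\sum_{j<i}q_j\,\E[S_{i-j-1}-S_i]-\sum_{j\ge i}q_j\,\E S_i .
\]
By \eqref{eq:mean}, $\E[S_{i-j-1}-S_i]=O((j+1)i^{-2/3})$, and $\sum_{j<i}(j+1)q_j=O(i^{1/3})$. The last two sums are thus $O(i^{-1/3})$. With $h=2\beta$, we deduce from \eqref{eq:q} and from the table that
\[
v_i\to h\,(h+1/u-1,\,1),\qquad\E[Y_iY_i^\top]\to\begin{pmatrix}h(1-h)&hp-(1-h)\beta\\hp-(1-h)\beta&1-u\end{pmatrix}.
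\]
Using $\alpha h=u$ and $p+\beta+u=\alpha$, we find $\operatorname{Cov}(S_n)/n\to\Sigma$.

If $\sigma_n$ is the standard deviation of a fixed linear form in $S_n$, then \eqref{eq:add} gives $\sigma_{2n}=\sqrt2\,\sigma_n+O(n^{1/3})$. Iterating, we obtain $\operatorname{Cov}(S_n)/n=\Sigma+O(n^{-1/6})$.

\step{3 - Coupling $S$ with Brownian motion.}
We use the following theorem of G\"otze and Zaitsev \cite{GZ}. Centered i.i.d.\ vectors $\xi_1,\dots,\xi_N$ of $\R^2$ with identity covariance can be coupled with independent standard Gaussian vectors so that the maximal difference between the partial sums has $L^s$ norm at most $C_sN^{1/s}\|\xi_1\|_s$.

Cover $(0,m]$ by $N\asymp m^{0.1}$ intervals of length $b=\lceil m^{0.9}\rceil$. We bound the successive errors in $L^s$, uniformly in time.
\begin{itemize}
\item Replacing $S_{jb}$ by the centered i.i.d.\ sum $\sum_{i\le j}(S_{(i-1)b,ib}-\E S_b)$ costs $O(Nb^{1/3})=O(m^{0.4})$.
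\item Correcting the covariance of the summands to $b\Sigma$ by a linear map costs $O(b^{-1/6}\sqrt m)$.
\item The Gaussian coupling costs $O(N^{1/s}\sqrt b)$.
\item The oscillations inside the intervals cost $O(m^{1/s}\sqrt b)$, by Step 1.
\end{itemize}
Given $A$, take $s$ large. Then $(S_n)_{n\le m}$ stays within $m^{0.46}$ of a Brownian motion, outside an event of probability $o(m^{-A})$. The processes $(S_{jm,jm+n})_{n\le m}$, $j\in\Z$, are independent. We couple each of them in this way and concatenate the Brownian motions.

\step{4 - The effect of old pieces.}
It remains to bound $\widehat Z_n-\widehat Z_0-S_n$ for $n\le m$. Its coordinates are nonnegative. They are at most the number of times $i\in[0,m)$ at which a piece born at some time $j\le0$ is on top with $r=0$. At such a time, $R_j=R_i$. By Step 1, w.o.p.\ $R_i-R_0\ge-x$ for all $i\in[0,m]$, where $x=m^{0.6}$. So only the pieces alive at time $0$ with $R_0-R_j\le x$ matter. Let $D'$ be their number.

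The variables $R_0-R_{j_k}+1$ are partial sums of i.i.d.\ positive variables, so the tail of $D'$ is submultiplicative. Take $n=\lceil x^2\rceil$. Since $R_0-R_{-n}$ is at least the second coordinate of $S_{-n,0}$, Step 3 shows that it exceeds $x$ with probability at least some $c>0$. In that case all the pieces counted by $D'$ were born after time $-n$. By Step 1, $\P(D'\le Cn^{1/3})\ge c/2$ for a suitable $C$. Thus $D'$ has an exponential tail on the scale $n^{1/3}\asymp m^{0.4}$.

Domination by geometric variables now gives $\max_{n\le m}|\widehat Z_n-\widehat Z_0-S_n|\le m^{0.41}$ w.o.p. By stationarity, the theorem follows with $\kappa=1/30$.\qed

\section{Basic properties of Brownian chains}\label{sec:BM}

In this section and the next, $\gamma\in(0,2)$ is arbitrary and $d=d_\gamma$. Here $W=(L,R)$ is a two-sided Brownian motion with correlation $-\cos(\pi\gamma^2/4)$, and chains use real times. We record an identity valid for every continuous path. If $J$ is a closed interval with left endpoint $a\ge s$, then
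\begin{equation}\label{eq:gap}
d_L(s,J)=L_s-\min_{[s,a]}L+\Big(\inf_JL-\min_{[s,a]}L\Big)_+ ,
\end{equation}
and symmetrically for intervals to the left of $s$. For $W$, the last term vanishes when $J$ is a half-line.

\subsection{Short chains visit few time intervals}

Let $\mathcal G$ be the graph on $\Z$ in which $i$ and $j$ are adjacent if $\delta(s,t)\le1$ for some $s\in[i,i+1]$ and $t\in[j,j+1]$.

\begin{lemm}\label{lem:tree}
There are $C,c>0$ such that every set $\Gamma=\{i_0<\dots<i_k\}$, with gaps $g_j=i_j-i_{j-1}$, satisfies
\[
\P(\Gamma\text{ induces a connected subgraph of }\mathcal G)\le C^k\prod_{j=1}^kg_j^{-1-2c}.
\]
\end{lemm}

\begin{proof}
We assume $k\ge1$.

\step{1 - Reduction to non-crossing arcs.}
Suppose that $\Gamma$ is connected and choose a spanning tree. Each of its edges is due to $L$ or to $R$. In the real tree coded by $L$, let $P_i$ be the segment between the images of $i$ and $i+1$. Any path from the image of $[i,i+1]$ to the image of its complement meets $P_i$. An edge $\{i,j\}$ due to $L$ therefore gives a segment of length at most $1$ joining $P_i$ to $P_j$. These segments and the $P_i$, $i\in\Gamma$, form a forest of total length at most $k+\sum_{i\in\Gamma}d_L(i,i+1)$.

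The components of this forest partition $\Gamma$. The partition is non-crossing, because for times $t_1<t_2<t_3<t_4$ the tree geodesic from $t_1$ to $t_3$ meets the one from $t_2$ to $t_4$. Join consecutive elements of each class by an \emph{$L$-arc} $e$, and let $|e|$ be the $d_L$-distance between its endpoints. Apart from branch points, each point of the forest separates an interval of times from its complement, so it is crossed by at most two of the corresponding geodesics. The sum of the $|e|$ is thus at most twice the length of the forest.

Define $R$-arcs likewise. Together the arcs connect $\Gamma$, and we keep a set $\mathcal A$ of $k$ arcs forming a spanning tree. Then
\[
|\mathcal A|:=\sum_{e\in\mathcal A}|e|\ \le\ V:=4k+2\sum_{i\in\Gamma}\big(d_L(i,i+1)+d_R(i,i+1)\big).
\]
The arcs of one type are determined by their sets of left and right endpoints, so there are at most $16^{k+1}$ possible sets $\mathcal A$. Also $\E e^{aV}\le C_a^k$ for every $a$. Let $c_\gamma=|\cos(\pi\gamma^2/4)|<1$. We will show that, for each fixed $\mathcal A$,
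\begin{equation}\label{eq:arcs}
\E e^{-|\mathcal A|}\le C^k\prod_jg_j^{-\frac12-\frac1{1+c_\gamma}} .
\end{equation}
Since $\frac12+\frac1{1+c_\gamma}>1$, the lemma then follows from $\P(|\mathcal A|\le V)\le\E[e^{-|\mathcal A|/s}e^{V/s}]$ and H\"older's inequality with $s>1$ close to $1$.

\step{2 - One gap for each arc.}
The \emph{face} of $e\in\mathcal A$ is the set of intervals $[i_{j-1},i_j]$ that lie under $e$ and under no shorter arc of $\mathcal A$ of the same type. As $\mathcal A$ is a spanning tree, the indicator vectors of the intervals under its arcs form a basis of $\R^k$. The indicator vectors of the faces are obtained from them by a unitriangular transformation, so they also form a basis. A nonzero term of their determinant matches the arcs bijectively with intervals in their faces. If $T_e$ is the total duration of the face of $e$, we conclude that $\prod_eT_e\ge\prod_jg_j$.

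For an $L$-arc $e$, concatenate the increments of $L$ over its face. This gives a Brownian motion of duration $T_e$, with final value $N_e$ and associated bridge $b_e$. Both $|N_e|$ and the depth of the minimum of this Brownian motion are at most $|e|+\sum_{e'}|e'|$, where $e'$ ranges over the $L$-arcs immediately under $e$. Proceed likewise for the $R$-arcs. Then
\[
\sum_e\big(|N_e|+|\min b_e|\big)\le6|\mathcal A|.
\]

\step{3 - The Gaussian estimate.}
If $L$ and $R$ were independent, all the $N_e$ and $b_e$ would be independent. The variance of any linear functional of $W$ is at least $1-c_\gamma$ times its value in the independent case. So, given all the bridges, the Gaussian vector $(N_e/\sqrt{T_e})_e$ has covariance at least a constant times the identity. Its conditional density is at most $C^k$, and the conditional expectation of $\exp(-\sum|N_e|/6)$ is at most $C^k\prod T_e^{-1/2}$.

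Nelson's hypercontractive inequality \cite{Ne} states that $\E[\Phi(L)\Psi(R)]\le\|\Phi\|_{1+c_\gamma}\|\Psi\|_{1+c_\gamma}$ for nonnegative functionals. Bridges of the same type are independent, and $\P(|\min b_e|\le x)\le Cx^2/T_e$. Hence
\[
\E\exp\Big(-\tfrac16\sum_e|\min b_e|\Big)\le C^k\prod_eT_e^{-1/(1+c_\gamma)},
\]
and \eqref{eq:arcs} follows.
\end{proof}

\begin{lemm}\label{lem:fewBM}
There are $\lambda_0,c\in(0,1)$ with the following property. Let $\cB^*$ be the set of times reached by $1$-chains of length at most $K^{\lambda_0}$ that start in $[0,1)$.
\begin{enumerate}
\item[(i)] For every $A$ there is $k$ such that, for large $K$, the set $\cB^*$ is covered by $k$ intervals of length $K$ with probability at least $1-K^{-A}$.
\item[(ii)] For large $K$, we have $\cB^*\subset(-K^2,K^2)$ with probability at least $1-K^{-c}$.
\end{enumerate}
\end{lemm}

\begin{proof}
By Lemma \ref{lem:tree}, if $C_1$ is large, the sum of $C_1^{-|\Gamma|}\prod g_j^c$ over all finite connected $\Gamma\ni0$ has expectation at most $1$. So there is $C_2\ge1$ such that, outside an event of probability $e^{-x}$, all these sets satisfy
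\begin{equation}\label{eq:entropy}
\sum_j\log(1+g_j)\le C_2(|\Gamma|+x).
\end{equation}
Let $S$ be a finite union of $1$-chains started in $[0,1)$, and let $k(n)$ be the number of intervals $[jn,(j+1)n)$ that it meets. For $n\ge1$, their indices form a connected set containing $0$ in the graph built from $(W_{nt}/\sqrt n)_t$. The set $S$ contains at least $k(\Lambda n)/2$ points at mutual distances larger than $\Lambda n$, and $\log(1+\cdot)$ is subadditive. Thus, for fixed $n$, outside an event of probability $e^{-x}$,
\begin{equation}\label{eq:double}
(k(\Lambda n)-2)\log\Lambda\le2C_2(k(n)+x)\qquad\text{for all such $S$ and all }\Lambda\ge1 .
\end{equation}

Take $x=(A+1)\log K$ and $\Lambda_0=e^{12C_2}$. With probability at least $1-K^{-A}$, inequality \eqref{eq:double} holds for all the powers $n=\Lambda_0^i\in[1,\sqrt K]$. Let $n_0$ be the largest of them. If $k(K)\ge k_0:=\lceil2+8C_2(A+1)\rceil$, the choice $\Lambda=K/n_0$ gives $k(n_0)\ge x$. The choice $\Lambda=\Lambda_0$ gives $k(n)\ge2k(\Lambda_0n)$ whenever $k(\Lambda_0n)\ge x\ge4$. By iteration,
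\[
|S|\ge k(1)\ge K^{2\lambda_0},\qquad\text{where }\lambda_0=\frac{\log2}{4\log\Lambda_0}.
\]
For large $K$ this is impossible if $S$ is a union of $k_0$ chains of length at most $K^{\lambda_0}$. This proves (i).

For (ii), apply (i) with $A=1$. The indices of the intervals $[jK,(j+1)K)$ that meet $\cB^*$ then form a connected set of bounded size. If $\cB^*\not\subset(-K^2,K^2)$, this set has $\sum\log(1+g_j)\ge\log K$. This contradicts \eqref{eq:entropy} with $x=\log K/(2C_2)$.
\end{proof}

\subsection{The exponent of Brownian chains}

The Brownian motion $W$ encodes a $\gamma$-quantum cone parametrized by $\mathbb C$, with area measure $\mathfrak m$, together with a space-filling SLE curve $\eta:\R\to\mathbb C$. Let $D$ be the LQG metric of the cone. It is a length metric inducing the Euclidean topology \cite{DDDF,GM}. We use three almost sure facts.
\begin{enumerate}
\item[(Q1)] The curve $\eta$ is continuous, onto, and tends to infinity at $\pm\infty$. It sends $0$ to $0$ and Lebesgue measure to $\mathfrak m$. We have $\eta(s)=\eta(t)$ if and only if $s$ and $t$ are joined by a $0$-chain. See \cite[Theorem 1.9 and Section 8]{DMS}, and \cite{GHMS} for the correlation when $\gamma<\sqrt2$.
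\item[(Q2)] For the metric $D$, the curve $\eta$ is locally H\"older continuous with every exponent less than $1/d$ \cite[Theorem 1.4]{GS}.
\item[(Q3)] For every $\eps>0$, the $D$-ball of radius $s$ has $\mathfrak m$-measure $O(s^{d-\eps})$ as $s\to0$, uniformly over centers in a compact subset of $\mathbb C\setminus\{0\}$ \cite[Theorem 1.1]{AFS}.
\end{enumerate}
Fact (Q3) is stated in \cite{AFS} for the whole-plane Gaussian free field. The field of the cone differs from it by a function that is continuous away from $0$, which changes $D$ and $\mathfrak m$ locally by bounded factors. Note that (Q1) implies $0\notin\eta([1,2])$.

\begin{prop}\label{prop:BM}
For every $\eps\in(0,1)$, w.o.p.\ as $K\to\infty$, every $t\in\R$ satisfies
\[
\delta(0,t)\le K\ \Rightarrow\ \Delta_1(0,t)\le K^{2/d+\eps},\qquad\Delta_1(0,t)\le K^{2/d}\ \Rightarrow\ \Delta_K(0,t)\le K^\eps .
\]
\end{prop}

\begin{proof}
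We first prove estimates without a rate, and then obtain the rate from independence.

\step{1 - Almost sure estimates.}
Write $D(s,t)$ for $D(\eta(s),\eta(t))$. We claim that almost surely there is $c>0$ such that, as $h\to0$, uniformly in $s,t\in[1,2]$,
\begin{align}
\delta(s,t)\le h\ &\Rightarrow\ D(s,t)\le h^{2/d-o(1)},\label{eq:a}\\
D(s,t)\le c\ &\Rightarrow\ \Delta_h(s,t)\le h^{-o(1)}\big(1+h^{-2/d}D(s,t)\big).\label{eq:b}
\end{align}
Fix $\eps'>0$. By Lemma \ref{lem:fewBM}(i), scaling and the Borel--Cantelli lemma, there is $k$ such that, for all small dyadic $h$ and all $s\in[1,2]$, the set $\{t:\delta(s,t)\le h\}$ is covered by $k$ intervals of length $h^{2-\eps'}$. Suppose that $d_L(s,t)\le h$. By (Q1), $\eta$ factors through the tree coded by $L$. It maps the tree geodesic from $s$ to $t$ to a path covered by the images of $k$ subintervals of $[1,2]$ of length at most $h^{2-\eps'}$. The same holds for $R$, and (Q2) gives \eqref{eq:a}.

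For \eqref{eq:b}, take a path from $\eta(s)$ to $\eta(t)$ of length at most $D(s,t)+h^{2/d}$. If $c$ is small, it stays in a fixed compact subset of $\mathbb C\setminus\{0\}$. Cut it into parts of length at most $h^{2/d}$. The cells $\eta([jh^2,(j+1)h^2])$ that meet it have diameter at most $h^{2/d-o(1)}$ by (Q2). By (Q3), each part meets at most $h^{-o(1)}$ cells. By (Q1) and the connectedness of the path, the corresponding time intervals are connected to one another through pairs of times at $\delta$-distance $0$. Each interval has $d_L$-diameter at most $h^{1-o(1)}$, hence $\Delta_h$-diameter at most $h^{-o(1)}$. This proves \eqref{eq:b}.

\step{2 - The rate.}
Fix $A$. By Lemma \ref{lem:fewBM}(ii) and scaling, there is $a$ such that the event $F=\{\cB_K(K^2)\subset(-K^a,K^a)\}$ has probability at least $1-K^{-A}$. Let $E$ be the event that $F$ holds and the conclusion of the proposition fails. By \eqref{eq:gap}, both $F$ and $E$ are determined by $W$ on $[-K^a,K^a]$.

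Let $b=a+A+1$ and $h=K^{-b}$, and rescale space by $h$ and time by $h^2$. The interval $[1,2]$ contains at least $K^A$ disjoint translates of the rescaled window, which give independent copies of $E$. By \eqref{eq:a} and \eqref{eq:b}, applied at the scales $h$ and $Kh$, almost surely none of these copies occurs when $K$ is large. Thus $(1-\P(E))^{K^A}\to1$, and $\P(E)=o(K^{-A})$.
\end{proof}

\section{Chains of a nearly Brownian walk}\label{sec:transfer}

Let $Z$ be as in Theorem \ref{th:univ}. By Definition \ref{def:NB}, each of its coordinates is almost surely unbounded below on both half-lines.

The difficulty is that a chain may jump between times so distant that the coupling error accumulated between them is much larger than $h$. We show that a short chain visits boundedly many time intervals, and that Brownian motion can reproduce any gluing of these intervals at a polynomial cost in probability. Proposition \ref{prop:BM} is strong enough to absorb this cost.

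\subsection{A transfer lemma}

A \emph{block} of length $m$ is an interval $[jm,(j+1)m]$ with $j\in\Z$. Let $U$ be a finite union of such blocks, including $[0,m]$. Let $\iota:U\to\R$ be the increasing map that fixes $0$, translates each component of $U$, and leaves gaps of length $m^2$ between consecutive components.

\begin{lemm}\label{lem:transfer}
For every $k$ there is $C$ such that the following holds for every $A$ and all large $m$, in the coupling of Definition \ref{def:NB}. Let $U$ be deterministic with at most $k$ blocks, and let $\mathcal E$ be a measurable set of paths. Outside an event of probability $km^{-A}+m^C\P(W\in\mathcal E)$, there exists a continuous path $Y\notin\mathcal E$ such that, for all $s,t\in U$,
\begin{gather}
\big|\delta_Z(s,t)\wedge\sqrt m-\delta_Y(\iota s,\iota t)\wedge\sqrt m\big|\le m^{(1-\kappa)/2},\label{eq:T1}\\
\delta_Z(s,U^c)\wedge\sqrt m\le\delta_Y(\iota s,(\iota U)^c)+m^{(1-\kappa)/2}.\label{eq:T2}
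\end{gather}
\end{lemm}

\begin{proof}
We first compress the heights. Let $\varphi(0)=0$, and let $\varphi$ have slope $1$ within distance $\sqrt m$ of $L(U)$ and slope $0$ elsewhere. The range of $\widetilde L=\varphi\circ L$ has length at most $3km$. Moreover, $d_{\widetilde L}(s,t)\wedge\sqrt m=d_L(s,t)\wedge\sqrt m$ for $s\in U$ and $t\in\R$, because $\varphi$ is nondecreasing, $1$-Lipschitz, and isometric on $[L_s-\sqrt m,L_s+\sqrt m]$. Define $\widetilde R$ likewise, and let $\widetilde Z=(\widetilde L,\widetilde R)$.

For a bounded gap of $U$, let $x$ be the initial value of $\widetilde Z$ minus its coordinatewise minimum on the gap, and let $x'$ be the final value minus this minimum. Both lie in $[0,3km]^2$. A Brownian motion of duration $m^2$ reproduces these four numbers up to an error $2$ with probability at least $m^{-C'}$, where $C'$ depends only on $k$ and $\Sigma$. Indeed, it suffices that, started from $x+(1,1)$, it stays in the positive quadrant, lies in $[1,2]^2$ at time $m^2/2$, and ends in $x'+[1,2]^2$. This can be achieved in $O(\log m)$ stages at dyadic distances from the boundary, each of which has probability bounded below by scaling.

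Let $Y$ be a Brownian motion whose increments on $\iota U$ are those of $W$ on $U$, and whose other increments are independent of $(Z,W)$. Given $(Z,W)$, it reproduces the data of all bounded gaps with probability at least $m^{-C}$, where $C=kC'$. By Markov's inequality, $\P(Y\in\mathcal E\mid Z,W)<m^{-C}$ outside an event of probability $m^C\P(W\in\mathcal E)$. Some realization $Y\notin\mathcal E$ then reproduces these data.

If the coupling succeeds on every block of $U$, then $|Y\circ\iota-\widetilde Z|=O(m^{1/2-\kappa})$ on $U$, and the same bound holds for the minima on corresponding bounded gaps. This gives \eqref{eq:T1}. Applying \eqref{eq:gap} to each gap, bounded or not, gives \eqref{eq:T2}.
\end{proof}

Fix $0<\theta\le\kappa/4$, put $\lambda=\lambda_0\theta/2$, and write $\cB(m)=\cB_{m^{1/2-\theta}}(m^\lambda)$ for the walk $Z$.

\begin{lemm}\label{lem:few}
There is $c>0$ such that $\P(\cB(m)\not\subset(-m,m))=O(m^{-c})$. Moreover, for every $A$ there is $k$ such that $\cB(m)$ is covered by $k$ intervals of length $m$ with probability $1-O(m^{-A})$.
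\end{lemm}

\begin{proof}
Couple $Z$ and $W$ on $[-m,m]$. If the coupling succeeds and $\cB(m)\not\subset(-m,m)$, then by \eqref{eq:gap} the path $W$ has a $2m^{1/2-\theta}$-chain of length at most $m^\lambda$ from $0$ to the complement of $(-m,m)$. Lemma \ref{lem:fewBM}(ii), rescaled and with $K=m^\theta/2$, gives the first claim.

For the second, let $m_0=m$ and $m_{j+1}=\lceil m_j^{1+\theta}\rceil$. The sets $\cB(m_j)$ increase with $j$. By the first claim, there is $J$ independent of $m$ such that $\cB(m_J)\subset(-m_J,m_J)$ with probability $1-O(m^{-A})$. We work on this event. We show by downward induction that, with probability $1-O(m^{-A})$, the set $\cB(m_j)$ is covered by a bounded number $k_j$ of intervals of length $m_j$. We can take $k_J=2$.

Assume the statement for $j+1$. Then $\cB(m_j)$ lies in a union $U$ of at most $2k_{j+1}+1$ blocks of length $m_{j+1}$, and there are polynomially many choices for $U$. Let $\mathcal E$ be the set of paths whose ball $\cB_{2m_j^{1/2-\theta}}(m_j^\lambda)$ cannot be covered by $k_j$ intervals of length $m_j$. By Lemma \ref{lem:fewBM}(i) with $K=m_j^{2\theta}/4$, we can make $\P(W\in\mathcal E)$ smaller than any prescribed power of $m$ by taking $k_j$ large. With probability $1-O(m^{-A})$, the conclusion of Lemma \ref{lem:transfer} then holds for all choices of $U$ at once.

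Since $\theta\le\kappa/4$, the error $m_{j+1}^{(1-\kappa)/2}$ is less than $m_j^{1/2-\theta}$. By \eqref{eq:T1}, $\iota$ sends $\cB(m_j)$ into the above ball of a path $Y\notin\mathcal E$. An interval of length $m_j$ meets at most one component of $\iota U$, so $\cB(m_j)$ is covered by $k_j$ such intervals.
\end{proof}

Applying the first claim with $m$ a large power of $H$, we get the following consequence. For every $A$ there is $a$ such that
\begin{equation}\label{eq:window}
\P\big(\cB_H(H^2)\not\subset[-H^a,H^a]\big)=O(H^{-A}).
\end{equation}

\begin{prop}\label{prop:step}
There is $\sigma>0$ such that the following holds for every $\eps\in(0,1)$, w.o.p.\ as $h\to\infty$. With $K=h^\sigma$, every $t\in\Z$ satisfies
\begin{align}
\delta(0,t)\le Kh\ &\Rightarrow\ \Delta_h(0,t)\le K^{2/d+\eps},\label{eq:U}\\
\Delta_h(0,t)\le K^{2/d}\ &\Rightarrow\ \Delta_{Kh}(0,t)\le K^\eps.\label{eq:L}
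\end{align}
\end{prop}

\begin{proof}
Take $\theta=\kappa/4$ and $\sigma=\lambda/2$, and let $m$ be the least integer with $m^{1/2-\theta}\ge Kh$. For large $h$, we have $m^\lambda\ge K^2$ and $m^{(1-\kappa)/2}\le h/4$. Let $\mathcal E$ be the set of paths that violate, for some $t$, one of the implications
\[
\delta(0,t)\le2Kh\Rightarrow\Delta_{h/2}(0,t)\le K^{2/d+\eps},\qquad\Delta_{2h}(0,t)\le K^{2/d}\Rightarrow\Delta_{Kh/2}(0,t)\le K^\eps .
\]
By Proposition \ref{prop:BM}, scaling and the bound $\Delta_{Kh/2}\le4\Delta_{2Kh}$, we have $W\notin\mathcal E$ w.o.p.

Fix $A$. By Lemma \ref{lem:few} and \eqref{eq:window}, with probability $1-O(h^{-A})$ the set $\cB(m)+[-1,1]$ lies in a union $U$ of boundedly many blocks of length $m$, chosen among polynomially many. Applying Lemma \ref{lem:transfer} to all these choices, we obtain a path $Y\notin\mathcal E$ satisfying \eqref{eq:T1} and \eqref{eq:T2} for this $U$.

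Let $h'\in\{h,Kh\}$, and consider chains from $0$ of length at most $K^2$. Such an $h'$-chain of $Z$ lies in $U$, and $\iota$ sends it to a $2h'$-chain of $Y$. Conversely, consider such an $h'/2$-chain of $Y$. As long as it stays in $\iota U$, pulling it back and rounding to the nearest integers gives an $h'$-chain of $Z$, since rounding changes $\delta$ by at most $1$. If it left $\iota U$, then \eqref{eq:T2} at its first exit would give a point of $\cB(m)$ within $1/2$ of $U^c$, which is impossible. So the whole chain can be pulled back. The two implications for $Y$ now give \eqref{eq:U} and \eqref{eq:L}.
\end{proof}

\subsection{Proof of Theorem \ref{th:univ}}

Fix a small $\eps>0$ and an integer $I$ with $(1+\sigma)^{-I}\le\eps$. For large $H$, set $h_i=H^{(1+\sigma)^{i-I}}$ and $K_i=h_i^\sigma$. Thus $h_0\le H^\eps$, $h_{i+1}=K_ih_i$ and $h_I=H$. By \eqref{eq:window}, stationarity and a union bound, w.o.p.\ \eqref{eq:U} and \eqref{eq:L} hold at all the scales $h_i$, with $0$ replaced by any point of $\cB_H(H^2)$. All the chains below stay in this set.

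Suppose that $\delta(0,t)\le H$. Refining every step of the chain with \eqref{eq:U}, from scale $h_I$ down to scale $h_0$, gives $\Delta_{h_0}(0,t)\le H^{2/d+\eps}$. Since the coordinates of $Z$ move by at most $1$, we have $\Delta_1\le h_0\Delta_{h_0}$, so $\Delta_1(0,t)\le H^{2/d+2\eps}$. By Definition \ref{def:NB}, w.o.p.\ $\delta(0,t)\le H$ for all $|t|\le H^{2-\eps}$. This proves the first assertion.

Suppose now that $\Delta_1(0,t)\le H^{2/d}$. We claim that
\[
\Delta_{h_i}(0,t)\le\rho_i:=H^\eps(H/h_i)^{2/d}(h_i/h_0)^{2\eps}\qquad(0\le i\le I).
\]
This is clear for $i=0$. If it holds for some $i<I$, then $\rho_i\ge K_i^{2/d}$, and we can cut the chain into at most $3\rho_iK_i^{-2/d}$ chains of length at most $K_i^{2/d}$. By \eqref{eq:L}, $\Delta_{h_{i+1}}(0,t)\le3\rho_iK_i^{\eps-2/d}\le\rho_{i+1}$. Therefore, w.o.p.,
\[
\cB_1(H^{2/d})\subset\cB_H(H^{3\eps}).
\]
Finally, let $\theta>0$ be arbitrarily small, choose $\eps\le\lambda_0\theta/6$, and let $m=\lceil H^{2/(1-2\theta)}\rceil$. The set on the right is contained in $\cB(m)$. By Lemma \ref{lem:few}, w.o.p.\ it has at most $m^{1+\theta}=H^{2+O(\theta)}$ elements. This proves the second assertion.\qed

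\section{The critical IIPT has growth exponent $d_{\sqrt3}$}\label{sec:end}

We return to the encoding walk and to $d=d_{\sqrt3}$. Let $\mathcal C_n\subset\mathcal C$ be the event that the piece $T$ has $n+2$ vertices, where $n\ge1$. Gluing the two boundary edges is a bijection from such pieces to the triangulations of the sphere with $3n$ edges and spin $\oplus$ at the root. It preserves distances and decreases the number of monochromatic edges by $0$ or $1$. By Lemma \ref{lem:green} and spin symmetry,
\begin{equation}\label{eq:dom}
\P_n\le\nu\,\P(\,\cdot\mid\mathcal C_n)\qquad\text{on events depending only on the rooted map.}
\end{equation}
By \cite[Definition 3 and Theorem 6]{AMS}, the total weight of the triangulations with $3n$ edges is of order $z_c^{-n}n^{-7/3}$. Hence $\P(\mathcal C_n)\asymp n^{-7/3}$. Events of overwhelming probability in $n$ therefore remain so after conditioning on $\mathcal C_n$. In particular, counting the letters $\lv$ shows that $\tau\le N:=\lceil2n/p\rceil$ w.o.p.\ given $\mathcal C_n$.

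Fix a small $\eps>0$. Call a time $i$ \emph{$\rho$-good} if:
\begin{enumerate}
\item $\Delta_1(i,j)\le\rho/3-1$ whenever $|j-i|\le\rho^{d-\eps}$;
\item every interval of $\lfloor\rho^{d-\eps}\rfloor$ integers containing $i$ carries at least $\rho^{d-2\eps}$ letters $\lv$;
\item at most $\rho^{d+\eps}$ times $j$ satisfy $\Delta_1(i,j)\le5\rho+9$.
\end{enumerate}
By Theorems \ref{th:walk} and \ref{th:univ} and Hoeffding's inequality, the probability $\pi_\rho$ that a given time is not $\rho$-good decays faster than any power of $\rho$. Suppose that $\mathcal C_n$ holds, that $i\in[0,\tau)$ is $\rho$-good, and that $\rho^d\le n$. Each letter $\lv$ in $[0,\tau)$ creates a different vertex, and $\tau>n$. So Lemma \ref{lem:qi} gives
\begin{equation}\label{eq:good}
\rho^{d-2\eps}\le|B_\rho(x)|\le\rho^{d+\eps}\qquad\text{for $x$ equal or adjacent to }x_i .
\end{equation}

\begin{proof}[Proof of Theorem \ref{th:finite}]
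Given $\mathcal C_n$, w.o.p.\ every time in $[0,N]$ is $\rho$-good for every integer $\rho\in[n^\eps,n]$. Every vertex is of the form $x_i$, so \eqref{eq:good} gives the volume bounds for $n^\eps\le\rho\le n^{1/d}$. For smaller radii they follow by monotonicity, with $\eps$ replaced by a constant multiple of $\eps$. The upper bound on volumes gives the lower bound on the diameter. The upper bound on the diameter follows from Lemma \ref{lem:qi} and the first condition of goodness with $\rho=\lceil N^{1/(d-\eps)}\rceil$. We conclude with \eqref{eq:dom}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:IIPT}]
Fix $\rho$, and call a vertex \emph{bad} if its ball violates the bounds in \eqref{eq:good}. With the convention of the proof of Lemma \ref{lem:qi}, at most one edge is drawn at time $i$, and it has $x_i$ as an endpoint. So, for large $n$, the number of edges with a bad endpoint is at most the number of times in $[0,\tau)$ that are not $\rho$-good.

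Almost surely on the event that $0$ is $\rho$-good, finitely many letters certify this fact. Indeed, $L$ and $R$ are unbounded below in both directions, so each ball $\cB_1(\cdot)$ is finite and determined by finitely many increments of $Z$. Each increment is determined by the letters read since the birth of the top piece. Hence, given $\eps'>0$, there is $w$ such that the letters in $[i-w,i+w]$ certify that $i$ is $\rho$-good with probability at least $1-\pi_\rho-\eps'$.

These certification events have a finite range of dependence. By Hoeffding's inequality, outside an event exponentially small in $n$, at most $(\pi_\rho+2\eps')N$ times in $[0,N)$ are not $\rho$-good. This remains true given $\mathcal C_n$. The law $\P_n$ is invariant under re-rooting at a uniform oriented edge, and badness of the root depends only on a ball of fixed radius. By local convergence and \eqref{eq:dom}, letting $\eps'\to0$,
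\[
\P_\infty(\text{the root is bad})=\lim_{n\to\infty}\P_n(\text{the root is bad})\le\frac{2\nu}{3p}\,\pi_\rho .
\]
This proves the first claim. The almost sure limit follows from the Borel--Cantelli lemma.
\end{proof}

\end{document}
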